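\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\theoremstyle{definition}
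\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[Maximality of Galois images on $H^2$]{Maximality of Galois images on second cohomology beyond type A}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety over a number field $K$, and let $T$ be the transcendental lattice in its second cohomology. We prove the following for all sufficiently large $\ell$.
\begin{enumerate}
\item[A.] Larsen's maximality conjecture holds for $H^2(X_{\bar K},\Q_\ell)$ if $T$ has rank at most $6$. More generally, it holds if commuting self-adjoint correspondences cut $T\otimes\C$ into pieces of dimension at most $6$.
\item[B.] If the connected monodromy group is $\SO(T)$ at one prime, then $T/\ell T$ is semisimple and its algebraic envelope is a product of groups $\SO_{n_i}$ with $n_i\geq 3$. In rank $5$ the mod $\ell$ image contains $\Omega_5(\F_\ell)$.
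\end{enumerate}
No relation to abelian varieties or automorphic forms is assumed. The Diophantine input is the vanishing of the Galois invariants of $T/\ell T$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K\subset\C$ be a number field and $X$ a smooth, projective, geometrically connected variety over $K$ of dimension at least $2$. Let $\Gamma_\ell$ be the image of $\Gal_K$ acting on $H^i(X_{\bar K},\Q_\ell)$, and $\bG_\ell$ its Zariski closure. Write $\bG_\ell^{\mathrm{ss}}$ for the quotient of $\bG_\ell^\circ$ by its radical and $\bG_\ell^{\mathrm{sc}}$ for the simply connected cover of $\bG_\ell^{\mathrm{ss}}$. Let $\Gamma_\ell^{\mathrm{sc}}\subset\bG_\ell^{\mathrm{sc}}(\Q_\ell)$ be the preimage of the image of $\Gamma_\ell\cap\bG_\ell^\circ(\Q_\ell)$. Larsen conjectured that $\Gamma_\ell^{\mathrm{sc}}$ is a hyperspecial maximal compact subgroup for $\ell\gg1$, and proved this for a set of primes of density one \cite{La}.

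Hui \cite{H15} attached to the mod $\ell$ image a connected reductive group $\bar\bG_\ell$, its \emph{algebraic envelope}. He showed that for $\ell\gg1$ its derived group has the same formal character as its $\ell$-adic counterpart. Groups of type A have no proper semisimple subgroups of the same rank, and Hui and Larsen deduced the conjecture for them \cite{HL16}. Formal characters cannot distinguish $\SO_5$ from $\SO_4$, however. Over an arbitrary number field, the general results beyond type A concern abelian and hyperk\"ahler varieties \cite{HL20,CM,TZ} and rest on Faltings' theorems \cite{Fal}. This paper treats the pair $\SO_4\subset\SO_5$ in the second cohomology of any variety.

From now on $i=2$. Fix a polarization of $X$. It defines a symmetric form on $H^2(X(\C),\Z(1))/\mathrm{torsion}$. The \emph{transcendental lattice} $T$ is the orthogonal complement of the N\'eron--Severi group $\NS$. Each $T\otimes\Z_\ell$ is an orthogonal representation of $\Gal_K$.

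\begin{definition}\label{width}
We say that $T$ has \emph{width at most $w$} if there is a commutative semisimple $\Q$-algebra of self-adjoint endomorphisms of $T\otimes\Q$, induced by algebraic correspondences on $X_{\bar K}$, whose simultaneous eigenspaces in $T\otimes\C$ have dimension at most $w$.
\end{definition}

A lattice of rank at most $w$ has width at most $w$.

\begin{thmA}[Main theorem]
Suppose that $T$ has width at most $6$. Then the following hold for $\ell\gg1$.
\begin{enumerate}
\item[(i)] If $\bG_\ell$ is connected, every irreducible constituent of $H^2(X_{\bar K},\bar\Q_\ell)$ is residually irreducible.
\item[(ii)] $\Gamma_\ell^{\mathrm{sc}}$ is a hyperspecial maximal compact subgroup of $\bG_\ell^{\mathrm{sc}}(\Q_\ell)$.
\end{enumerate}
\end{thmA}

The proof also gives information in arbitrary rank.

\begin{corB}
Suppose that $T$ has rank $n\geq3$ and that, for one prime $\ell_0$, the connected monodromy group of $T\otimes\Q_{\ell_0}$ is the full special orthogonal group. Then the following hold for $\ell\gg1$.
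\begin{enumerate}
\item[(i)] $T\otimes\Q_\ell$ and $T/\ell T$ are semisimple. Over an algebraic closure, the connected monodromy group of the first and the algebraic envelope of the second each have the form $\prod_j\SO_{n_j}$, where $\sum n_j=n$, every $n_j\geq3$, and at most one $n_j$ is odd.
\item[(ii)] If $n=5$, both groups are $\SO_5$, and the image of $\Gal_K$ on $T/\ell T$ contains $\Omega_5(\F_\ell)$.
\end{enumerate}
\end{corB}

\begin{remark}
Consider a smooth projective family over a curve. Suppose that the transcendental lattice of the geometric generic fibre has rank $5$ and connected geometric monodromy $\SO_5$. By \cite{CT}, Corollary B(ii) applies to all but finitely many fibres of bounded degree over $K$. The Hodge numbers may be $(2,1,2)$, in which case the period domain is not Hermitian symmetric.
\end{remark}

\begin{remark}
We do not prove Larsen's conjecture in general, even for surfaces. The method detects invariant vectors, so it does not exclude $\SO_a\times\SO_b\subset\SO_{a+b}$ with $a,b\geq3$. The first such subgroup of full rank is $\SO_4\times\SO_3\subset\SO_7$. This is the reason for the bound $6$.
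\end{remark}

The subgroup $\SO_4\subset\SO_5$ fixes a vector, so what we need is a mod $\ell$ form of the Tate conjecture for divisors (Theorem \ref{inv}). Skorobogatov and Zarhin \cite{SZ} proved it for abelian varieties and K3 surfaces. See Moonen \cite{Mo} for $\ell$-adic results when $h^{2,0}=1$. We know no published reference for an arbitrary variety, and we give a full proof in \S2.

As in the work of Artin and Swinnerton-Dyer \cite{ASD}, an invariant class defines a torsor under a Jacobian fibration. Some multiple of the class has a small Betti representative, and then the torsor is analytically close to one with a section. A Schwarz lemma shows that many jets of global sections are very small at one archimedean place. On the other hand the torsor has no multisection of small degree, which implies that these jets can be prescribed freely. The product formula then gives a contradiction. This pattern of argument comes from Masser--W\"ustholz \cite{MW} and Bost \cite{Bo}. In \S3 we combine Theorem \ref{inv} with algebraic envelopes to prove Theorem A and Corollary B. The main symbols are listed below.

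\medskip
\begin{tabular}{ll}
$T$ & the transcendental lattice\\
$u$ & the coordinate on $\PP^1$\\
$\cA$, $\cB$ & abelian schemes over open subsets of $\PP^1$\\
$Y'$, $Y$ & torsors under $\cA$, $\cB$, depending on $\ell$\\
$\Delta_A$, $\Delta$ & the diagonals in the fibres of $\cB$, $Y$ at $u=0$\\
$\cH$, $\cL$, $\cM$ & line bundles or $\Q$-line bundles\\
$\bG_W$, $\bar\bG_W$ & the monodromy group and algebraic envelope of $W$
\end{tabular}

\section{Galois invariants of $T/\ell T$}

The main result of this section is the following.

\begin{theorem}\label{inv}
For every $X$ and $K$ as above, $(T/\ell T)^{\Gal_K}=0$ for $\ell\gg1$.
\end{theorem}

The ingredients are prepared in \S\S2.1--2.4 and the proof is in \S2.5. We may replace $K$ by a finite extension that does not depend on $\ell$.

\subsection{Torsors}

Restriction to a smooth complete intersection surface is injective on $H^2(\,\cdot\,,\Q)$. Since $T\otimes\Q$ contains no nonzero Hodge class, it maps into the transcendental part of the surface. Blowing up points does not change $T$. We may therefore assume that $X$ is a surface with a Lefschetz fibration $f:X\to\PP^1$ of genus at least $2$, which has a section and is smooth over $0$ and $\infty$. Let $\Sigma$ be the set of critical values and $U=\PP^1\setminus\Sigma$.

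Let $\cA\to U$ be the quotient of the relative Jacobian by its constant part. Let $g$ be its relative dimension and $\VV$ its local system of period lattices. The monodromy of $\VV$ is generated by unipotent local monodromies, so its Zariski closure is connected. Hence every geometrically simple factor of the generic fibre of $\cA$ has infinite local monodromy at some point of $\Sigma$. In particular there is no constant part over any finite cover, and $H^0(U_{\bar K},\cA[\ell])=0$ for $\ell\gg1$.

Classes in $T$ are orthogonal to all components of all fibres. The Leray spectral sequence therefore embeds $T\otimes\Q$ in $H^1(\PP^1,j_*\VV_\Q)$, where $j:U\hookrightarrow\PP^1$; a constant sheaf contributes nothing to this group. After multiplying by a fixed integer we obtain an injection
\[
T\longrightarrow H^1(U(\C),\VV)
\]
whose image is trivial on a small punctured disc about each point of $\Sigma$. Its reduction mod $\ell$ is Galois equivariant for $\ell\gg1$.

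The class of a section of $\cA$ has a multiple that comes from $\NS$. So the classes of sections form a subgroup of the finitely generated group $H^1(U(\C),\VV)$ that meets $T$ trivially. By the Kummer sequence,
\begin{equation}\label{kummer}
T/\ell T\hookrightarrow H^1(U_\C,\cA)\qquad(\ell\gg1).
\end{equation}

Suppose that Theorem \ref{inv} fails. \emph{For the rest of \S2, $\ell$ is a large prime with $(T/\ell T)^{\Gal_K}\neq0$.} Positive constants $C,c$ may change from line to line, but never depend on $\ell$ or on the integer $D$ introduced below. Put
\[
\eps=\ell^{-1/\operatorname{rk}T}.
\]
The preimage in $T$ of an invariant line has index $\ell^{\operatorname{rk}T-1}$. By Minkowski's theorem there is $\beta\in T$, nonzero and invariant mod $\ell$, with
\begin{equation}\label{small}
|\beta/\ell|\leq C\eps
\end{equation}
for a fixed norm on $T\otimes\mathbb R$. As $H^0(U_{\bar K},\cA[\ell])=0$, the class $\beta$ defines an $\cA[\ell]$-torsor $P\to U$ over $K$. Let $Y'$ be the induced $\cA$-torsor. It has a finite \'etale map $\pi':Y'\to\cA$ with $\pi'(P)=0$ and $\pi'(y+b)=\pi'(y)+\ell b$.

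The fibre $Y'_0$ need not have a rational point. We use two copies of it, and its diagonal serves as a substitute. Fix $t\in K^\times$ with $\Sigma\cap t^{-1}\Sigma=\emptyset$, and write $t^*$ for pullback by $u\mapsto tu$. Over $V=U\cap t^{-1}U$ put
\[
\cB=\cA\times_V t^*\cA,\qquad Y=Y'\times_V t^*Y',\qquad \pi:Y\to\cB .
\]
With $A=\cA_0$, the fibres at $0$ are $A\times A$ and $Y'_0\times Y'_0$. Let $\Delta_A$ and $\Delta$ be their diagonals.

Let $\cB^0\to\PP^1$ be the identity component of the N\'eron model, with zero section $e$. Fix an embedding $\cB^0\subset\PP^r\times\PP^1$ over $\PP^1$ such that $\cH=\cO(1,0)$ is symmetric on $\cB^0$. Put $\cH_0=\cH\otimes(e^*\cH)^{-1}$. Then
\begin{equation}\label{cube}
[\ell]^*\cH\cong\cH_0^{\ell^2}\otimes e^*\cH\quad\text{on }\cB^0 .
\end{equation}
Indeed, the two sides agree on the generic fibre and along $e$, and all fibres of $\cB^0$ are irreducible.

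Let $Y^c$ be the normalization in $Y$ of the closure of $\cB^0$. Let $F$ be the class of a fibre of $Y^c\to\PP^1$ and $\cL=\ell^{-2}\pi^*\cH$. Then $\cL$ is nef, and $\cL+\tau F$ is ample for $\tau>0$. We shall fix small rational numbers $s,\tau>0$ that are independent of $\ell$. For sufficiently divisible $D$ put
\[
\cM=\pi^*\cO(D/\ell^2,\tau D)\equiv D(\cL+\tau F).
\]
At each place $v$ of $K$, metrize $\cO(1,0)$ and $\cO(0,1)$ by the maximum of the coordinates, and let $\|\cdot\|_v$ be the resulting supremum norm on sections. Let $v_0$ be the place given by $K\subset\C$, and let $\cI$ be the ideal of $\Delta$ in $Y^c$.

Over a compact part of the analytification of $V$, the metric on $\cH$ is within a bounded factor of the canonical metric on $\cH_0$. Hence the metrics on the two sides of \eqref{cube} differ there by a factor of at most $C^{\ell^2}$.

\subsection{A Schwarz lemma}

Cover $\PP^1(\C)$ by finitely many discs $U_i'$, each relatively compact in a concentric disc $U_i$. Arrange that $U_0$ is centred at $0$ with closure in $V$. Arrange also that each point outside $V$ is the centre of one $U_i$ and lies in the closure of no other.

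The $(\VV\oplus t^*\VV)$-torsor defined by $\beta$ is trivial over each $U_i\cap V$. Choose trivializations for a basis of $T$ and extend them linearly, making those of the two factors agree at $u=0$. Reducing mod $\ell$ gives holomorphic sections $\sigma_i$ of $Y$ over $U_i\cap V$ with
\[
\pi\sigma_i=0,\qquad \sigma_i-\sigma_j=\exp(\beta_{ij}/\ell),\qquad Q_0:=\sigma_0(0)\in\Delta .
\]
Here the $\beta_{ij}$ are periods, and $|\beta_{ij}/\ell|\leq C\eps$ by \eqref{small}.

Fix a frame of $\operatorname{Lie}\cB^0$ near each $\bar U_i$. We use the charts
\[
(U_i\cap V)\times\C^{2g}\longrightarrow Y,\qquad (u,z)\mapsto\sigma_i(u)+\exp(z).
\]
In these charts $\pi=[\ell]\circ\exp$. Fix frames of $e^*\cH$ and $\cO(0,1)$ near $\bar U_i$, and a frame of $\exp^*\cH_0$ that equals the rigidification along $z=0$. By \eqref{cube} these give a frame of $\cM$. A section $\phi\in H^0(Y^c_\C,\cM)$ thus becomes a collection of holomorphic functions $\phi_i(u,z)$. They are locally bounded at the punctures because \eqref{cube} holds on $\cB^0$, so they extend to $U_i\times\C^{2g}$.

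\begin{proposition}\label{schwarz}
There are a rational $p\in(0,1)$ and $c_0\in(0,1)$ with the following property. Let $0<s<1/2$, $\tau=ps$, and let $\ell$ be large in terms of $s$. Then every $\phi\in H^0(Y^c_\C,\cI^{sD}\cM)$ satisfies
\[
|\phi_0(u,z)|\leq C^D\eps^{c_0sD}\|\phi\|_{v_0}\qquad(u\in U_0',\ |z|\leq\eps),
\]
where $C$ may depend on $s$.
\end{proposition}

\begin{proof}
Assume $\|\phi\|_{v_0}=1$ and $\ell^{-2}\leq\tau$. Until the last step the constants do not depend on $s$ or $\tau$. Put
\[
M(\rho)=\max_i\ \sup\{\log|\phi_i(u,z)|:u\in U_i',\ |z|\leq\rho\}.
\]
Over a compact subset of $V$, our frame of $\exp^*\cH_0$ has canonical norm $1+O(|z|)$ for $|z|$ bounded. So our frame of $\cM$ has norm $\exp O(D|z|+D/\ell^2+\tau D)$ there. The maximum principle in $u$ gives $M(\tau)\leq CD$.

The transition maps are affine in $z$, with bounded linear part and with translation part $O(\eps)$. Hence for $\eps\leq\rho\leq\tau$ and $u\in U_i\cap U_j$,
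\begin{equation}\label{glue}
\sup_{|z|\leq\rho}\log|\phi_i(u,z)|\leq\sup_{|z|\leq C\rho}\log|\phi_j(u,z)|+C\tau D .
\end{equation}

Let $C_1$ be a large constant and $C_1\eps\leq\rho\leq\tau$. Since the $U_j'$ cover $\PP^1(\C)$, \eqref{glue} gives $\log|\phi_i|\leq M(\rho)+C\tau D$ on $U_i\times\{|z|\leq\rho/C\}$ for every $i$. The function $\phi_0$ vanishes to order $sD$ at the origin, because $Q_0\in\Delta$. By the usual Schwarz lemma, the bound improves by $csD$ on $U_0'\times\{|z|\leq\rho/2C\}$.

Suppose such an improvement holds over $U_i'$, and $U_j'$ meets $U_i'$. By \eqref{glue} it holds for $\phi_j$ over $U_i'\cap U_j'$, after dividing the radius by $C$ and losing $C\tau D$. The two-constants theorem in the variable $u\in U_j$ then gives a fixed fraction of this improvement over all of $U_j'$. After boundedly many steps we reach every disc, and obtain
\[
M(\rho/C_1)\leq M(\rho)-c_1sD+C_1\tau D
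\]
for some $c_1\in(0,1)$. Take $p\leq c_1/2C_1$, and iterate $\lfloor\log(\tau/\eps)/\log C_1\rfloor$ times starting from $\rho=\tau$.
\end{proof}

\subsection{Separation of jets along $\Delta$}

Let $\cK=\C(u)$ and extend $\operatorname{ord}_{u=0}$ to $\bar\cK$. For $Q\in\cB(\bar\cK)$, let $\iota(Q)$ be the order at $Q$ of the ideal of $\Delta_A$ in $\cB$. This ideal contains $u$, so $0\leq\iota\leq1$. Let $\bar\iota(Q)$ be the mean of $\iota$ over the $\cK$-conjugates of $Q$. Define $\iota$ on $Y(\bar\cK)$ in the same way using $\cI$. Since $\Delta$ is a torsor under $\Delta_A$,
\begin{equation}\label{ultra}
\iota(Q-Q')\geq\min(\iota(Q),\iota(Q'))\geq\iota(Q)\iota(Q')\qquad(Q,Q'\in Y(\bar\cK)).
\end{equation}
Let $\hat h$ be the N\'eron--Tate height on $\cB(\bar\cK)$ attached to $\cH$.

\begin{lemma}\label{bog}
For every $\theta>0$ there is $\eta>0$ such that the set of $Q\in\cB(\bar\cK)$ with $\hat h(Q)\leq\eta$ and $\bar\iota(Q)\geq\theta$ is finite.
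\end{lemma}

\begin{proof}
Otherwise there is a sequence of pairwise non-conjugate points with $\bar\iota\geq\theta$ and $\hat h\to0$. Passing to a subsequence, we may assume it is generic in a $\cK$-irreducible subvariety $Z$ of positive dimension. The abelian variety $\cB_{\bar\cK}$ has no constant part. By the geometric Bogomolov theorem \cite{GH}, an irreducible subvariety with Zariski dense points of arbitrarily small height is then a torsion coset. So the geometric components of $Z$ are torsion cosets.

The two factors of $\cB_{\bar\cK}$ have no common isogeny factor, because they degenerate over disjoint sets. Every abelian subvariety is therefore a product of subvarieties of the two factors. Consequently no component of the reduction of $Z$ at $u=0$ is contained in $\Delta_A$.

By the equidistribution theorem \cite{Fab,Gu}, the conjugates of a generic small sequence equidistribute for the canonical measure on the Berkovich space of $Z$. At a place of good reduction this measure is supported over the generic points of the reduction. The function $\iota$ is continuous and vanishes there. Hence $\bar\iota\to0$, a contradiction.
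\end{proof}

Take $p$ from Proposition \ref{schwarz}. Apply Lemma \ref{bog} with $\theta=p^2/18$, and call the resulting finite set $\Xi$. Fix a rational $s\in(0,1/2)$ such that $13s\leq\eta$, and such that $\cH-3sE_A$ is nef on the blow-up of $A\times A$ along $\Delta_A$, where $E_A$ is the exceptional divisor. Put $\tau=ps$. From now on constants may depend on $s$.

\begin{proposition}\label{jets}
If $\ell$ is large, and $D$ is sufficiently large and divisible in terms of $\ell$, then
\[
H^0(Y^c,\cM)\longrightarrow J:=H^0(Y^c,\cM/\cI^{2sD}\cM)
\]
is surjective.
\end{proposition}

\begin{proof}
Blow up $\Delta$, which is smooth and lies in the smooth locus of $Y^c$. Let $E$ be the exceptional divisor. It suffices to prove that $\xi=\cL+\tau F-3sE$ is nef. Indeed $\cL+\tau F-2sE$ is then ample, and Serre vanishing gives $H^1(Y^c,\cI^{2sD}\cM)=0$.

Suppose $\xi\cdot Z<0$ for an irreducible curve $Z$ over $\C$. Then $E\cdot Z>0$. The bundle $\cI/\cI^2$ is an extension of trivial bundles, so $-E|_E$ is nef and $Z\not\subset E$. We have $Y_0\cong A\times A$ with $\cL\equiv\cH$, so by the choice of $s$ the curve $Z$ does not lie in the strict transform of $Y_0$. Thus $Z$ dominates $\PP^1$, say with degree $m$. By \eqref{kummer}, $\ell$ divides $m$.

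Let $Q_1,\dots,Q_m\in Y(\bar\cK)$ be the points of the generic fibre of $Z$. Then $E\cdot Z=\sum_j\iota(Q_j)$, and $\xi\cdot Z<0$ gives
\[
\frac1m\sum_j\iota(Q_j)>\frac p3,\qquad \frac1m\,\cL\cdot Z<3s .
\]
The Weil height of $\cH$ differs from $\hat h$ by a bounded amount, and $\ell(Q_j-Q_k)=\pi Q_j-\pi Q_k$. Therefore
\[
\hat h(Q_j-Q_k)\leq12s+C\ell^{-2}\leq\eta .
\]
By \eqref{ultra}, the mean of $\bar\iota(Q_j-Q_k)$ over all pairs $(j,k)$ is at least $p^2/9=2\theta$. So $Q_j-Q_k\in\Xi$ for at least $\theta m^2$ pairs. Each element of $\Xi$ arises from at most $m$ pairs. Hence $\ell\leq m\leq|\Xi|/\theta$, which is false for large $\ell$.
\end{proof}

\subsection{Bounds at all places}

Fix a basis $y_1,\dots,y_g$ of the invariant differentials of $A$ over $K$. Through the difference map $Y_0\to A$, it trivializes the quotient of $\cI/\cI^2$ by the subbundle spanned by $u$. Order the monomials $\mu=u^iy^a$ by total degree $|\mu|$, then by $i$, then lexicographically.

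This order filters $\cM/\cI^{2sD}\cM$, with one graded piece $\cM|_\Delta$ for each $\mu$ of degree less than $2sD$. Ample bundles on abelian varieties have no $H^1$, so the graded pieces of $J$ are copies of
\[
H=H^0(\Delta,\cM).
\]
If the coefficients of a section $\phi$ before $\mu$ vanish, its coefficient $c_\mu\phi\in H$ is defined.

\begin{proposition}\label{local}
There are constants $C_v\geq1$, independent of $\ell$ and $D$ and equal to $1$ for almost all $v$, such that
\[
\|c_\mu\phi\|_v\leq C_v^D\|\phi\|_v
\]
whenever $\ell$ is large, $|\mu|<2sD$, and $c_\mu\phi$ is defined.
\end{proposition}

The point is that nothing is lost at the places above $\ell$. This rests on the following consequence of the crystalline comparison theorem.

\begin{lemma}\label{flat}
Let $\cX$ be a smooth proper model of $X$ over an open part of $\operatorname{Spec}\cO_K$. Let $\ell\gg1$ and $v\mid\ell$, and view $\cX$ over $\mathsf W=W(\bar\F_\ell)\supset\cO_v$. Then every Galois-invariant class in $H^2(X_{\bar K},\mu_\ell)$ comes from $H^2_{\mathrm{fl}}(\cX_{\mathsf W},\mu_\ell)$.
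\end{lemma}

\begin{proof}
By \cite{FM}, $H^2(X_{\bar K},\F_\ell)$ corresponds to the Fontaine--Laffaille module $H^2_{\mathrm{dR}}$ of the special fibre. The Fontaine--Laffaille functor is fully faithful in weights $[0,\ell-2]$ \cite{FL}. So the invariants of $H^2(X_{\bar K},\mu_\ell)$ over $\mathsf W[1/\ell]$ are the elements of $\mathrm{Fil}^1H^2_{\mathrm{dR}}$ fixed by the divided Frobenius $\varphi_1$. These lift to the cohomology of the syntomic sheaf $\ker(1-\varphi_1)$. That sheaf is $\mu_\ell$, and this identification is compatible with the comparison map \cite{FM}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Call a finite place $v$ \emph{good} if the following hold:
\begin{itemize}
\item $t$ is a unit at $v$;
\item $f$ and its section extend to $\cX$, and $f$ is smooth over $\cO_v[[u]]$;
\item $\cA$ and $\cB\subset\PP^r$ extend to abelian schemes over $\cO_v[[u]]$;
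\item the $y_j$ form an integral basis of invariant differentials.
\end{itemize}
Almost all places are good. For such $v$ put $R=\cO_{\C_v}[[u]]$. We claim that $Y'$ has a section $\sigma$ over the open unit disc over $\C_v$ with $\pi'\sigma\in\cA(R)$.

If $v\nmid\ell$, then $\cA[\ell]$ is constant on the disc. A disc has no nontrivial $\Z/\ell$-torsors, so $P$ has a section, and for this section $\pi'\sigma=0$.

If $v\mid\ell$, lift $\beta$ mod $\ell$ to flat cohomology by Lemma \ref{flat} and restrict it to the smooth proper curve $\cX\times_{\PP^1}\operatorname{Spec}\mathsf W[[u]]$. The associated Brauer class vanishes. Indeed a twisted line bundle exists on the closed fibre by Tsen's theorem; it deforms because $H^2(\cO)=0$ on a curve; and it algebraizes. So the restricted class is the mod $\ell$ Chern class of a line bundle. Its relative degree is divisible by $\ell$, since $\beta$ is orthogonal to the fibres. Twisting by $\ell$ times a multiple of the section, we may take this degree to be $0$. Thus $P$ is the Kummer torsor $[\ell]^{-1}(\nu)$ of some $\nu\in\cA(R)$. Then $Y'$ has a section with $\pi'\sigma=\pm\nu$. This proves the claim.

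Now let $Q\in\Delta(\C_v)$, and write $Q=(\sigma(0)+b,\sigma(0)+b)$. Lift $b$ to $b(u)\in\cA(R)$. Choose coordinates on the formal group of $\cA$ whose differentials at $u=0$ are the $y_j$, and write $[y]$ for the point with coordinates $y$. Define a map on the open unit polydisc by
\[
\psi(u,y)=\bigl(\sigma(u)+b(u)+[y],\ \sigma(tu)+b(tu)\bigr).
\]
The composite $\pi\psi$ is a point of $\cB$ over $\cO_{\C_v}[[u,y]]$. So $\psi^*\cM$ has a frame of norm $1$. In this frame $\psi^*\phi$ is a power series bounded by $\|\phi\|_v$, and its coefficient of $u^iy^a$ is $c_\mu\phi(Q)$. This proves the proposition for good $v$, with $C_v=1$.

Let $v$ be one of the finitely many other places; then $v\nmid\ell$ for large $\ell$. We show that $P$ is trivial over a disc about $0$ that does not depend on $\ell$. This is clear if $v$ is archimedean. If $v$ is finite, then over a small disc the family of curves is pulled back from the universal deformation of the stable reduction of $X_0$. By Abhyankar's lemma, the $\ell$-torsion of its Jacobian is trivialized by $\ell$-th roots of the parameters that smooth the nodes. These parameters pull back to invertible functions on the disc, and such functions have $\ell$-th roots. So $\cA[\ell]$ is constant there, and $P$ is trivial as before.

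Over this disc $Y\cong\cB$ with $\Delta=\Delta_A$ and $\pi=[\ell]$. By \eqref{cube}, $\cM\cong\cH^D$ there, and the metrics agree up to a factor $C^D$. The desired bound is now Cauchy's inequality on a fixed neighbourhood of the proper variety $\Delta_A$ in $\cB$.
\end{proof}

\subsection{Proof of Theorem \ref{inv}}

Fix a large $\ell$ and let $D\to\infty$ through sufficiently divisible integers. Let $k$ be the number of monomials $\mu$ with $|\mu|<2sD$, and let $N=\dim J=k\dim H$. Then $N\leq CD^{2g+1}$.

The section ring of $\cL+\tau F$ is a finite module over a subring generated by monomials in the coordinates, and these monomials have norm at most $1$ at every place. So $H^0(Y^c,\cM)$ is spanned by products of a monomial with one of finitely many generators. By Proposition \ref{jets} we can choose $\phi_1,\dots,\phi_N\in H^0(Y^c,\cM)$ that map to a basis of $J$ and satisfy
\begin{equation}\label{height}
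\sum_vn_v\log\|\phi_j\|_v\leq B_\ell .
\end{equation}
Here $n_v=[K_v:\Q_v]/[K:\Q]$, and $B_\ell$ does not depend on $D$.

Let $\omega\neq0$ be the image of $\phi_1\wedge\dots\wedge\phi_N$ in $\det J=(\det H)^{\otimes k}$. Norm $\det H$ at $v$ by the infimum of $\prod_j\|h_j\|_v$ over all expressions of an element as $h_1\wedge h_2\wedge\cdots$ over $\C_v$. We bound $\sum_vn_v\log\|\omega\|_v$ from both sides.

\medskip
\noindent\textit{Lower bound.} The points of $\Delta$ above torsion points of $\Delta_A$ are Zariski dense, and their heights for $\cM$ are at most $CD$. Choose $\dim H$ of them on which evaluation of $H$ is injective. Evaluate $\omega$ on these points and apply the product formula. This gives
\begin{equation}\label{lower}
\sum_vn_v\log\|\omega\|_v\geq-CDN-N\log N .
\end{equation}

\medskip
\noindent\textit{Upper bound at any place.} Given a flag in the span of the $\phi_j$ over $\C_v$, we can replace the $\phi_j$ by a basis adapted to the flag with the same exterior product. The product of the norms grows by a factor of at most $N^N$ if $v$ is archimedean (use John's ellipsoid and Gram--Schmidt). It grows by a factor arbitrarily close to $1$ if $v$ is finite. Apply this to the filtration of \S2.4. By Proposition \ref{local},
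\begin{equation}\label{upper}
\|\omega\|_v\leq N^{\delta_vN}\,C_v^{DN}\prod_j\|\phi_j\|_v ,
\end{equation}
where $\delta_v=1$ for archimedean $v$ and $\delta_v=0$ otherwise.

\medskip
\noindent\textit{Upper bound at $v_0$.} In the chart over $U_0$, choose linear coordinates $z=(y,\zeta)$, where $y$ is as in \S2.4 and $\zeta$ is a coordinate on $\Delta$. The chart identifies $(\Delta,Q_0,\cM)$ with $(\Delta_A,0,\cH^D)$, and the metrics agree up to a factor $C^D$. Since $\cH$ is very ample, monomials in fixed sections of $\cH$ give, for every multi-index $b$ with $|b|\leq D$, a section
\[
\vartheta_b\in H_\C,\qquad \vartheta_b=\zeta^b+O(|\zeta|^{|b|+1}),\qquad\|\vartheta_b\|_{v_0}\leq C^D .
\]

Put $\kappa=c_0s/4$. Consider the graded pieces $\mu=u^iy^a$ with
\[
sD\leq|\mu|<2sD,\qquad |a|\leq\kappa D .
\]
In each of them, refine the flag using the Taylor coefficients of $\zeta^b$ for $|b|\leq\kappa D$, ordered by degree. Let $\phi$ be the adapted basis vector indexed by $(\mu,b)$. Then $c_\mu\phi$ has leading term $\gamma\zeta^b$, where $\gamma$ is the coefficient of $u^iy^a\zeta^b$ in $\phi_0$. As $\phi$ is a section of $\cI^{sD}\cM$, Proposition \ref{schwarz} and Cauchy's inequality give
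\[
|\gamma|\leq C^D\eps^{c_0sD-|a|-|b|}\|\phi\|_{v_0}\leq C^D\eps^{2\kappa D}\|\phi\|_{v_0}.
\]
Replacing each such $c_\mu\phi$ by $\gamma\vartheta_b$ is a unipotent change of basis of $H_\C$, so it does not change $\omega$. There are at least $cD^{2g+1}$ such pairs $(\mu,b)$, which is a fixed positive proportion of $N$. Hence at $v_0$ the bound \eqref{upper} improves by a factor $C^{DN}\eps^{cDN}$.

\medskip
Sum over $v$, use \eqref{height} and \eqref{lower}, divide by $DN$, and let $D\to\infty$. We obtain
\[
c\log(1/\eps)\leq C
\]
with constants independent of $\ell$. Since $\eps=\ell^{-1/\operatorname{rk}T}$, this bounds $\ell$ and proves Theorem \ref{inv}.\qed

\section{Maximality of $\Gamma_\ell$}

\subsection{Algebraic envelopes}

All conclusions of Theorem A and Corollary B may be checked over a finite extension of $K$. So assume that $\bG_\ell$ is connected for all $\ell$, and that $\NS$ and the correspondences of Definition \ref{width} are defined over $K$. Then
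\[
H^2(X_{\bar K},\Q_\ell(1))=(T\otimes\Q_\ell)\oplus(\NS\otimes\Q_\ell),
\]
and the second summand is trivial.

Let $W$ be a subrepresentation of the semisimplification of $H^2(X_{\bar K},\bar\Q_\ell(1))$. Write $\bG_W$ for its monodromy group and $\bar W$ for its semisimplified reduction. The \emph{formal bi-character} of a reductive group is the formal character of the group together with that of its derived group. For a compatible system it is independent of $\ell$ \cite{H13}. We use the following two results.

\begin{theorem}[Hui; \cite{H15} and {\cite[Theorem 3.12]{H23}}]\label{env}
There is a finite Galois extension $L/K$ such that, for $\ell\gg1$ and every $W$, the image of $\Gal_L$ on $\bar W$ lies in a connected reductive group $\bar\bG_W$ that acts semisimply and has the following properties.
\begin{enumerate}
\item[(i)] $\bar\bG_W$ and $\bG_W$ have the same formal bi-character.
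\item[(ii)] $\Gal_L$ and $\bar\bG_W$ have the same commutant on $\bar W$.
\item[(iii)] If $W$ is irreducible and all simple factors of $\bG_W$ are of type A, then $\bar W$ is irreducible.
\end{enumerate}
\end{theorem}

\begin{theorem}[Hui--Larsen {\cite[Theorem 1.2]{HL20}}]\label{crit}
For $\ell\gg1$, the group $\Gamma_\ell^{\mathrm{sc}}$ is hyperspecial maximal compact if the commutants of $\Gal_K$ on the semisimplified $\ell$-adic cohomology and on its semisimplified reduction have the same dimension.
\end{theorem}

Apply Theorem \ref{inv} over $L$. For $\ell\gg1$ we get
\begin{equation}\label{noinv}
(T\otimes\bar\F_\ell)^{\Gal_L}=0,\quad\text{and hence}\quad(T\otimes\bar\Q_\ell)^{\Gal_L}=0 .
\end{equation}

\subsection{Orthogonal representations without invariants}

The envelope acts on a semisimplification, whereas \eqref{noinv} concerns the representation itself. The next lemma passes between the two.

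\begin{lemma}\label{orth}
Let $\mathsf V$ be an orthogonal representation of a group $\Gamma$ over an algebraically closed field of characteristic not $2$, with $\mathsf V^\Gamma=0$. Suppose that every nontrivial composition factor is self-dual and has multiplicity one. Then $\mathsf V$ is an orthogonal direct sum of nontrivial irreducible orthogonal representations.
\end{lemma}

\begin{proof}
Let $W$ be an irreducible subrepresentation. It is nontrivial, and it is either nondegenerate or totally isotropic. In the second case $\mathsf V/W^\perp\cong W^\vee\cong W$ would be a second occurrence of $W$. So $\mathsf V=W\oplus W^\perp$, and we conclude by induction.
\end{proof}

\begin{proposition}\label{blocks}
Let $\ell\gg1$, and let $T'$ be a Galois-stable orthogonal direct summand of $T\otimes\bar\Z_\ell$ of rank $n\geq3$. Suppose that the semisimplification $W$ of $T'\otimes\bar\Q_\ell$ has the formal bi-character of the standard representation of $\SO_n$. Then $T'\otimes\bar\Q_\ell$ and $T'\otimes\bar\F_\ell$ are semisimple. Each of $\bG_W$ and $\bar\bG_W$ has the form $\prod_j\SO_{n_j}$, acting in the standard way, with $\sum n_j=n$, every $n_j\geq3$, and at most one $n_j$ odd.
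\end{proposition}

\begin{proof}
Let $\bG$ be either group. By Theorem \ref{env}(i) it is semisimple of rank $\lfloor n/2\rfloor$. Its weights are $\pm e_i$ for $1\leq i\leq\lfloor n/2\rfloor$, together with $0$ if $n$ is odd, each with multiplicity one. For $\ell\gg1$ the representation of $\bar\bG_W$ lifts to characteristic zero \cite[\S3.3]{H15}, so the two cases can be treated together.

The root reflections permute the $\pm e_i$. So every root is proportional to some $e_i$ or some $e_i\pm e_j$. Join $i$ and $j$ when a root of the second kind involves both. Since $\bG$ is semisimple, the roots supported on a connected set $I$ of indices span a space of dimension $|I|$. Hence $\bG$ is a product of groups $\SO_{2|I|}$ with $|I|\geq2$, $\SO_{2|I|+1}$, and $\Sp_{2|I|}$. It acts by the sum of their standard representations and possibly one trivial representation. At most one summand has odd dimension.

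These summands are self-dual and pairwise non-isomorphic. They remain irreducible and non-isomorphic under $\Gal_L$: for $\bG_W$ this follows from connectedness, and for $\bar\bG_W$ from Theorem \ref{env}(ii). By \eqref{noinv} and Lemma \ref{orth}, the representation is semisimple under $\Gal_L$ and has no trivial or symplectic constituent. As $\ell\nmid[L:K]$, it is semisimple under $\Gal_K$ too.
\end{proof}

\subsection{Proofs of Theorem A and Corollary B}

\begin{proof}[Proof of Theorem A]
For $\ell\gg1$ the form on $T\otimes\bar\Z_\ell$ is unimodular, and the idempotents of the algebra in Definition \ref{width} are integral. So $T\otimes\bar\Z_\ell$ is an orthogonal direct sum of Galois-stable submodules $T'$ of rank at most $6$.

Let $W$ be an irreducible constituent of one $T'\otimes\bar\Q_\ell$. If all simple factors of $\bG_W$ are of type A, then $\bar W$ is irreducible by Theorem \ref{env}(iii). Otherwise, since $\dim W\leq6$, the derived group of $\bG_W$ is $\Sp_4$, $\SO_5$ or $\Sp_6$ in its standard representation.

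The semisimplification of $T'\otimes\bar\Q_\ell$ is orthogonal, and $W$ is its only constituent of dimension greater than $3$. So $W$ is orthogonal, and $\bG_W=\SO_5$. Any other constituent would be a self-dual character of a connected group, hence trivial. Lemma \ref{orth} and \eqref{noinv} exclude this. Thus $T'$ has rank $5$. By Proposition \ref{blocks} we have $\bar\bG_W=\SO_5$, and $\bar W$ is irreducible by Theorem \ref{env}(ii). This proves (i).

By Chebotarev's theorem, there is a place of good reduction whose Frobenius takes distinct values on distinct weights of the monodromy group. This property does not depend on $\ell$, because neither the Frobenius eigenvalues nor the number of distinct weights does. Non-isomorphic constituents have different multisets of weights, hence different multisets of eigenvalues at this place. For $\ell\gg1$ distinct eigenvalues remain distinct mod $\ell$. So non-isomorphic constituents have non-isomorphic reductions. Together with (i), this shows that the two commutants in Theorem \ref{crit} have the same dimension. This proves (ii).
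\end{proof}

\begin{proof}[Proof of Corollary B]
By \cite{H13}, the semisimplification of $T\otimes\Q_\ell$ has the formal bi-character of $\SO_n$ for every $\ell$. So (i) is Proposition \ref{blocks} with $T'=T\otimes\bar\Z_\ell$.

If $n=5$, the only possible partition has a single part, so both groups are $\SO_5$. By Theorem A(ii), $\Gamma_\ell^{\mathrm{sc}}$ is a maximal compact subgroup of $\mathrm{Spin}(T)(\Q_\ell)$. It is contained in $\mathrm{Spin}(T)(\Z_\ell)$, so the two groups are equal. The Galois image on $T\otimes\Z_\ell$ therefore contains the image of $\mathrm{Spin}(T)(\Z_\ell)$, whose reduction mod $\ell$ is $\Omega_5(\F_\ell)$. This proves (ii).
\end{proof}

\end{document}
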